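# Residually finite Poincaré duality pairs of dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an orientable 3-dimensional Poincaré duality pair of groups with non-empty boundary comes from a compact aspherical 3-manifold if and only if the group is residually finite. This gives an intrinsic characterization of classical knot groups, and a characterization of the aspherical 2-complexes that are homotopy equivalent to orientable 3-manifolds with incompressible boundary. It also proves Wall's conjecture for residually finite orientable $PD_3$ groups that contain $\mathbb Z^2$ or split over a surface group.

## Introduction

Turaev [Tu2] carried Thurston's norm over from 3-manifolds to finite 2-complexes, with graphs in the role of surfaces, and bounded it from below by Fox calculus. Behind this analogy stands an older question: which 2-complexes actually come from 3-manifolds, and can Fox calculus tell? The expected answer is Poincaré duality. Wall's conjecture predicts that every 3-dimensional Poincaré duality group, or pair of groups, comes from an aspherical 3-manifold. It is open in both cases; see [Wa], [Hi], [DH].

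Our main theorem proves the conjecture for orientable pairs with non-empty boundary whose group is residually finite. All 3-manifold groups are residually finite, so the result is a characterization. We assume no coherence, hyperbolicity, linearity or finite presentability, and the boundary may have any genus.

The conjecture is known for solvable groups [Th], for groups with an infinite cyclic normal subgroup [Bo], and for groups mapping onto $\mathbb Z$ with finitely generated kernel [HK]. A recent preprint [OA] proves Cannon's conjecture, which is the closed hyperbolic case. The work closest to ours is that of Thomas [Th], who deduces realizability from a given hierarchy, and that of Kapovich and Kleiner [KK]. They found surface subgroups in non-free subgroups of type $FP_2$ and proposed to build a hierarchy from them.

We first carry out this plan for locally indicable groups, with rational coefficients. We then close up a residually finite pair by a 3-manifold with prescribed triple cup products, and study the largest locally indicable quotients of the finite covers. The cup products produce pieces of degree one in these quotients, and degree one excludes torsion. A shortening argument places the original group inside one such piece.

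Here is one consequence. A group $G$ is the group of a non-trivial knot in $S^3$ if and only if it is residually finite, forms an orientable Poincaré duality pair of dimension 3 with a subgroup $T\cong\mathbb Z^2$, and is normally generated by an element of $T$. This is a classical-dimensional counterpart of Kervaire's characterization of high-dimensional knot groups [Ke].

## 1. Planes in Poincaré duality groups

**1.1 Duality pairs.** Let $R$ be $\mathbb Z$ or $\mathbb Q$. Let $G$ be a group of type $FP$ over $R$, with a finite family $\mathcal S$ of subgroups. We call $(G,\mathcal S)$ a *$PD_3$ pair over $R$* if cap product with a class $[G,\mathcal S]\in H_3(G,\mathcal S;R)$ gives Poincaré–Lefschetz duality for all $RG$-modules. Thus all our pairs are orientable. If $\mathcal S=\emptyset$, then $G$ is a *$PD_3$ group*.

We use the following facts from [BE]. They are stated there for $\mathbb Z$, but their proofs are formal and apply to $\mathbb Q$. Suppose $\mathcal S\ne\emptyset$, and let $\Delta$ be the kernel of the augmentation $\bigoplus_{S\in\mathcal S}R[G/S]\to R$.

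- The pair is a $PD_3$ pair if and only if $G$ is a 2-dimensional duality group with dualizing module $H^2(G;RG)\cong\Delta$. In particular, $G$ is one-ended.
- The members of $\mathcal S$ are then $PD_2$ groups, and the boundary of $[G,\mathcal S]$ is the sum of fundamental classes of these groups.
- The double of $G$ along $\mathcal S$ is a $PD_3$ group.

As for manifolds, duality shows that $2\chi(G)=\sum_S\chi(S)$ and that the kernel of $\bigoplus_S H_1(S;\mathbb Q)\to H_1(G;\mathbb Q)$ is Lagrangian.

A *surface group* is the fundamental group of a closed orientable surface of positive genus. A torsion-free orientable $PD_2$ group over $\mathbb Q$ is a surface group [Bo]; for $\mathbb Z$ see [EL]. A pair is *realizable* if it consists of the fundamental group and the boundary subgroups of a compact orientable aspherical 3-manifold with incompressible boundary.

A group is *locally indicable* if each non-trivial finitely generated subgroup maps onto $\mathbb Z$. This property passes to subgroups, extensions and direct products.

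**1.2 Notation.** Throughout this section, $\pi$ is a torsion-free $PD_3$ group over $\mathbb Q$, and $\hat\pi$ contains $\pi$ as a normal subgroup of finite index. The group $\pi$ is one-ended, and its subgroups of infinite index have dimension at most 2 over $\mathbb Q$ (by the argument of [St]).

We work in a Cayley graph of $\hat\pi$. Let $N_r(A)$ be the $r$-neighborhood of $A$, and write $A\prec A'$ if $A\subset N_r(A')$ for some $r$. For a subgroup $B$, call $A$ *$B$-finite* if $A\prec B$. The complement of $N_r(B)$ has finitely many $B$-orbits of components. Those that are not $B$-finite are called *deep*.

Let $B\le\pi$ and let $V$ be a $\mathbb QB$-module. Shapiro's lemma and duality give $H_2(B;V)\cong H^1(\pi;\operatorname{Ind}_B^\pi V)$. Concretely,
$$H_2(B;V)\cong\frac{\{\delta f:\ \delta f \text{ is $B$-equivariant with $B$-finite support}\}}{\{\delta f:\ f\text{ is $B$-equivariant with $B$-finite support}\}},\tag{1.a}$$
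where $f$ runs over $V$-valued functions on the vertices. For $B'\le B$, the map on homology is summation over $B/B'$.

We call $\pi$ *homologically coherent* if all its finitely generated subgroups are of type $FP$ over $\mathbb Q$. The use of a division ring in the next lemma follows [JL].

**1.3 Lemma.** *If $\pi$ is locally indicable, then it is homologically coherent.*

*Proof.* Let $H\neq1$ be an $n$-generator subgroup of infinite index. By [JLA], $\mathbb QH$ embeds in a division ring $\mathcal D$. Consider the $\mathcal D$-linear map $H_2(H;\mathcal D)\to H^1(H;\mathcal D)$ sending $\delta f$ to the cocycle $h\mapsto f(hx)-hf(x)$. We show that it is injective.

An element of the kernel is represented by an equivariant $f$. For large $r$, this function is constant on each component $U$ of the complement of $N_r(H)$. If $U$ is fixed by some $h\ne1$, then $(h-1)f(U)=0$, so $f(U)=0$. If $U$ has trivial stabilizer, then its frontier is finite, so $U$ is finite because $\pi$ is one-ended. Hence $f$ has $H$-finite support.

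Thus $H_2(H;\mathcal D)$ is finite-dimensional. The relation module $M$ of $H$ is projective, and the sequence $0\to H_2(H;\mathcal D)\to M\otimes_H\mathcal D\to\mathcal D^n$ is exact. So $M\otimes_H\mathcal D$ is finite-dimensional. Write $M$ as a summand of a free module. Since $\mathbb QH\subset\mathcal D$, the module $M$ involves only finitely many coordinates, and so it is finitely generated. ∎

The next lemma is the rational version of the core theorem of [KK].

**1.4 Lemma.** *Let $H\le\pi$ be one-ended, of infinite index and of type $FP$ over $\mathbb Q$. For large $r$, each deep component of the complement of $N_r(H)$ contains exactly one deep component of the complement of $N_{r'}(H)$, for every $r'\ge r$. The stabilizers of the deep components are surface groups. Taken up to conjugacy, one for each orbit, they form with $H$ a $PD_3$ pair over $\mathbb Q$ with non-empty boundary.*

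*Proof.* Set $D=H^2(H;\mathbb QH)$, so that $H_2(H;V)=\operatorname{Hom}_H(D,V)$. Let $E_r$ be the set of deep components, and let $\Delta_r$ be the kernel of $\mathbb Q[E_r]\to\mathbb Q$.

A homomorphism $\Delta_r\to V$ gives a function $E_r\to V$ that is equivariant for an affine action of $H$ on $V$. Extend it equivariantly to all vertices. By (1.a) we obtain a map $\operatorname{Hom}_H(\Delta_r,V)\to\operatorname{Hom}_H(D,V)$, natural in $V$. It is therefore induced by a homomorphism $\theta_r:D\to\Delta_r$. These homomorphisms are compatible as $r$ varies.

Take $V=\mathbb Q^H$, so that $\operatorname{Hom}_H(-,V)$ is the linear dual. Then (1.a) says that $D^*$ is the increasing union of the spaces $\Delta_r^*$. So each $\theta_r$ is onto, and each functional on $D$ vanishes on some $\ker\theta_r$.

The kernels decrease and have zero intersection. If none were zero, we could pick linearly independent vectors from infinitely many of them, and a functional equal to 1 on all these vectors. Hence $D\cong\Delta_r$ for large $r$. The sets $E_r$ therefore stabilize, and 1.1 gives the rest. ∎

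It follows that *a homologically coherent $\pi$ with $b_1(\pi)>0$ is locally indicable.* Indeed, a finitely generated subgroup of infinite index is a free product of a free group and one-ended groups. Each one-ended factor has $b_1>0$, by the lemma and the Lagrangian property.

**1.5 Planes.** Let $S\le\pi$ be a surface group. In Lemma 1.4 we then have $D=\mathbb Q$, so there are two deep components, each invariant under $S$. This gives an $S$-invariant partition of the vertices into two *sides* $Y,Y^*$, unique up to $S$-finite changes. We call it a *plane* $P$. We also write $P$ for a connected, $S$-invariant, $S$-finite subgraph containing all edges from $Y$ to $Y^*$. The deep components in Lemma 1.4 are sides of planes.

Two planes are *parallel* if their groups are commensurable. A set $A$ *meets $Y$ deeply* if $A\cap Y\not\prec P$. A plane $P'$ *crosses* $P$ if it meets both sides of $P$ deeply. We need three properties.

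(i) *If $P'\prec Y$, then $Y^*\prec Z$ for some side $Z$ of $P'$.* Indeed, for large $r$ the deep component in $Y^*$ is connected and misses $P'$. So crossing is symmetric. Two planes do not cross exactly when a side of one is $\prec$ a side of the other. Planes on opposite sides of a third plane do not cross. Also, $Y\prec Z$ implies $Z^*\prec Y^*$.

(ii) *Crossing planes meet, and their groups have infinite intersection.* Otherwise $P\cap P'$ is finite. Since $P'$ is one-ended, all but a finite part of it then lies on one side of $P$.

(iii) *Let $\mathcal C$ be a family of translates of finitely many planes, connected under the crossing relation. If $P$ crosses no member of $\mathcal C$, then it crosses no plane $P'\prec\bigcup\mathcal C$.*

To see this, note that the translates meeting $P$ fall into finitely many $S$-orbits. So there is one $r$ such that each member of $\mathcal C$ lies in $N_r(Y)$ or in $N_r(Y^*)$. A member lying in both is parallel to $P$, and is then the only member. Otherwise, by (i), crossing members lie on the same side. In either case $\bigcup\mathcal C$ is $\prec$ one side of $P$.

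**1.6 Lemma.** *Let $\pi$ be homologically coherent and let $B\le\pi$ be finitely generated of infinite index. Let $Y$ be a $B$-invariant set such that $\delta1_Y$ has $B$-finite support. Then there are finitely many planes with groups in $B$, and a number $r$, with the following property. Any $x\in Y$ and $y\notin Y$ outside $N_r(B)$ lie on different sides of a $B$-translate of one of these planes.*

*Proof.* Write $B$ as a free product of a free group and one-ended groups $B_j$. Since $H_2(B;\mathbb Q)=\bigoplus H_2(B_j;\mathbb Q)$, formula (1.a) gives
$$\delta1_Y=\sum_j\sum_{b\in B/B_j}b\,\delta f_j+\delta u .$$
Here $\delta f_j$ is $B_j$-invariant with $B_j$-finite support, and $u$ is $B$-invariant with $B$-finite support.

Restrict this equation to a connected $B_i$-cocompact subgraph, which is one-ended. Every term $b\,\delta f_j$ other than $\delta f_i$ has finite support there, because $B_i\cap bB_jb^{-1}=1$. So it is the coboundary of a unique finitely supported function. These functions add up to a $B_i$-invariant function. Therefore $f_i$ is $B_i$-invariant.

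Up to a function with $B_i$-finite support, $f_i$ is thus an invariant combination of indicator functions of deep components of $B_i$. These components are sides of planes. Now sum the displayed equation along a path from $x$ to $y$. ∎

The following proposition produces "embedded" planes. Grouping sets into components under crossing is a device from [DS].

**1.7 Proposition.** *Let $\pi$ be homologically coherent and let $\varphi:\hat\pi\to\mathbb Z$ be a homomorphism. Let $c_1,\dots,c_k\in\pi$ satisfy $\varphi(c_i)\neq0$. Then there are planes $P_1,\dots,P_k$ such that $\langle c_i\rangle$ meets both sides of $P_i$ deeply, and no two $\hat\pi$-translates of these planes cross.*

*Proof.* We may assume that $\varphi$ is onto and $\varphi(c_i)>0$.

*Walls.* By [BS], $\hat\pi$ is an HNN extension dual to $\varphi$ with finitely generated edge group. Apply Lemma 1.6 to the half of the Cayley graph determined by an edge of the Bass–Serre tree. We obtain finitely many planes with groups in $\ker\varphi$. Call their translates by $g\in\hat\pi$ *walls of level $\varphi(g)$*. For some integer $a>0$, the walls of level 0 lie in $\{|\varphi|<a\}$, and
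$$\text{any } x,y \text{ with } \varphi(x)\le-a,\ \varphi(y)\ge a\text{ are separated by a wall of level }0.\tag{1.b}$$
Indeed, such $x,y$ are separated in the tree by an edge of level 0, and the exceptional set in Lemma 1.6 has bounded $\varphi$.

*Components.* Consider the graph whose vertices are the walls of levels $0,\dots,2a$ and whose edges are the crossings. By (ii), $\ker\varphi$ acts on it cocompactly.

The stabilizer of a component $\mathcal C$ is therefore finitely generated, and it acts cocompactly on $\bigcup\mathcal C$. It is one-ended: the stabilizers of walls are one-ended, and those of crossing walls have infinite intersection, so it cannot split over a finite group. Lemma 1.4 applies to its intersection with $\pi$.

Fix $r$ so that, for every $\mathcal C$, the deep components $U$ of the complement of $N_r(\bigcup\mathcal C)$ are sides of planes $P_U$. Such a $U$ lies on one side of each wall of $\mathcal C$. Together with (iii), this shows that $P_U$ crosses no wall of level $0,\dots,2a$.

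*Choice of a plane.* Fix $c=c_i$. Let $\ell$ be a $c$-periodic path, with tails $\ell_-$ and $\ell_+$ on which $\varphi\to-\infty$ and $\varphi\to+\infty$. Consider the pairs $(\mathcal C,U)$ such that $U$ contains a tail of $\ell_-$ but not of $\ell_+$.

Such pairs exist by (1.b). There are finitely many, because $\ell$ must meet $N_r(\bigcup\mathcal C)$, and $\varphi$ is bounded on these sets. Choose one with $U$ minimal for $\prec$, and set $P_i=P_U$.

We claim that $P_i$ crosses no wall of non-negative level. Suppose it crosses a wall $W'$, necessarily of level greater than $2a$. By (1.b), some wall $W$ of level 0 has a side $Z$ containing a tail of $\ell_-$, with $W'\subset Z^*$.

The planes $W$ and $P_i$ do not cross, and $Z^*$ meets both sides of $P_i$ deeply. By (i), $Z$ is $\prec$ a side of $P_i$. Because of $\ell_-$, we get $Z\prec U$. In particular, $Z$ contains no tail of $\ell_+$.

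Let $U'$ be the deep component containing a tail of $\ell_-$ for the component of $W$. Then $U'\subset Z\prec U$, and $U'$ belongs to one of our pairs. By minimality $U\prec Z$, so $W$ is parallel to $P_i$. This is impossible, since $W'$ crosses $P_i$ but not $W$.

Finally, let $\varphi(g)\ge0$. The plane $gP_j$ is $\prec$ the union of a crossing-connected family of walls of non-negative level. By (iii) it does not cross $P_i$. The case $\varphi(g)<0$ follows by symmetry. ∎

**1.8 Trees.** We use the theorems of Scott and Swarup [SS, Theorems 2.5 and 2.8]. An almost invariant set over a finitely generated subgroup that crosses none of its translates gives a splitting over a commensurable subgroup. Finitely many splittings over finitely generated subgroups that do not cross one another have a common refinement.

In our setting this says the following. If no two $\hat\pi$-translates of $P_1,\dots,P_k$ cross, then $\hat\pi$ acts minimally and without inversions on a tree whose edges $e$ determine planes $P_e$. Up to parallelism, these are exactly the given translates. The edge stabilizers in $\pi$ are surface groups; they are orientable by (1.a).

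For a finitely generated subgroup $L$, let $\operatorname{Min}(L)$ be its minimal subtree, taken to be empty if $L$ is elliptic. Then $L$ meets both sides of $P_e$ deeply if and only if $e\subset\operatorname{Min}(L)$.

**1.9 Lemma.** *In a minimal splitting of $\pi$ over surface groups, the number of edge groups up to conjugacy and commensurability is bounded in terms of $\pi$.*

*Proof.* The group $\pi$ acts freely and cocompactly on a connected simplicial 2-complex with $H_1(-;\mathbb Q)=0$. Map it equivariantly to the tree. The preimages of the midpoints of edges form disjoint two-sided tracks.

An edge $e$ with group $S$ defines a non-zero class in $H_2(S;\mathbb Q)$ by (1.a). This class is a sum of classes coming from the stabilizers of the tracks over $e$. So one of these stabilizers is not free, and hence has finite index in $S$.

Parallel tracks have conjugate stabilizers. The number of disjoint non-parallel tracks in the finite quotient complex is bounded [Du]. ∎

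## 2. Locally indicable pairs

**2.1 Theorem.** *A locally indicable $PD_3$ pair over $\mathbb Q$, with empty or non-empty boundary, is realizable.*

Rational coefficients are essential in Section 4. The proof takes up the rest of this section.

**2.2 Reduction to small pairs.** Call a pair $(H,\mathcal T)$ with $\mathcal T\ne\emptyset$ *small* if it has the following property. Whenever $H$ splits over a surface group $S$ with all members of $\mathcal T$ elliptic, $S$ is commensurable with a conjugate of a member of $\mathcal T$.

The double of a locally indicable pair is locally indicable, since the kernel of the folding map is free. Let $\pi$ be the given group if the boundary is empty, and its double otherwise. In both cases $\pi$ splits over surface groups. In the first case this follows from 1.3, 1.7 and 1.8. By Lemma 1.9, we may refine this splitting so that the number counted there is maximal.

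Let $H$ be a vertex group and $\mathcal T$ the family of incident edge groups. The group $H$ is finitely generated. It is one-ended, since a free splitting of $H$ would extend to $\pi$. Its deep components are the branches of the tree at the vertex. By Lemma 1.4, $(H,\mathcal T)$ is a $PD_3$ pair over $\mathbb Q$. By maximality it is small.

Isomorphisms of surface groups are induced by homeomorphisms. So realizations of the vertex pairs can be glued to a realization of the given pair. It remains to realize a small locally indicable pair $(H,\mathcal T)$.

**2.3 Mirrors.** Let $\hat\pi$ be obtained by amalgamating $H$ with $T\times\mathbb Z/2$ along $T$, for every $T\in\mathcal T$. The double $\pi$ of $H$ has index 2 in $\hat\pi$.

The Bass–Serre tree $\mathsf M$ of $\hat\pi$ has two kinds of vertices, which we call *chambers* and *mirrors*. Let $o$ be the chamber with stabilizer $H$. A mirror $m$ has valence two and stabilizer $T_m\times\langle r_m\rangle$, and $m$ is the only fixed point of the involution $r_m$. We also write $m$ for the plane of $T_m$.

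By the Lagrangian property, each $T\in\mathcal T$ has non-zero image in $H_1(H;\mathbb Q)$. So there is a homomorphism $\varphi:H\to\mathbb Z$ that is non-zero on every $T$. Extend it to $\hat\pi$ by killing the involutions. Apply Proposition 1.7, with one element $c_i$ in each $T$, and then 1.8.

We obtain a $\hat\pi$-tree $\mathsf T$ in which each $T$ is non-elliptic, and each plane $P_e$ crosses some mirror. The action on $\operatorname{Min}(H)\subset\mathsf T$ decomposes $H$ as a finite graph of groups. We now identify its edge and vertex groups.

**Claim 1.** *Each edge group is the fundamental group of a compact orientable surface $F_e$ with non-empty boundary. The induced splittings of the groups $T\in\mathcal T$ are dual to systems of disjoint simple closed curves. These curves correspond bijectively to the boundary circles of the $F_e$, and have the same groups.*

Let $E$ be the stabilizer in $\pi$ of an edge $e$, and suppose that $P_e$ crosses $m$. Then $e\subset\operatorname{Min}(T_m)$. The fixed subtree of $r_m$ in $\mathsf T$ is $T_m$-invariant, so it contains $e$. Hence $r_m$ normalizes $E$.

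The involution $r_m$ does not centralize $E$, since otherwise $E$ would fix $m$. By Nielsen's theorem, the fixed subgroup of a non-trivial involution of a surface group is cyclic. With 1.5(ii), this shows that $E\cap T_m$ is infinite cyclic.

So $E$ acts on its minimal subtree in $\mathsf M$, and $T_m$ acts on its minimal subtree in $\mathsf T$, with infinite cyclic edge groups. Such splittings of surface groups are dual to systems of disjoint simple closed curves [MS, Theorem III.2.6].

Now let $e\subset\operatorname{Min}(H)$. Then $o$ lies in the minimal subtree of $E$ in $\mathsf M$. Otherwise a mirror would separate $H$ from $P_e$, and by 1.5(i) the group $H$ would be $\prec$ one side of $P_e$. Thus the edge group $E\cap H$ is the group of a subsurface $F_e$.

Both the boundary circles of the $F_e$ and the curves on the boundary surfaces are indexed by the $H$-orbits of pairs $(e,m)$, where $m$ is adjacent to $o$ and crosses $P_e$. In both cases the group is $E\cap T_m$. This proves Claim 1.

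**Claim 2.** *Each vertex group $A_v$ is free.*

The group $A_v$ is finitely generated. If it is not free, it has a one-ended free factor $A$. Let $P$ be the plane of a deep component of $A$, with group $S\le A$. We check that $gP$ does not cross $P$, for any $g\in\pi$.

- If $g\notin H$, a mirror separates the two planes.
- If $g\in H\setminus A_v$, a plane $P_e$ separates them.
- If $g\in A_v\setminus A$, their groups intersect trivially.
- If $g\in A$, they bound equal or disjoint deep components.

Moreover, no translate of $P$ crosses a mirror. By 1.8, $\pi$ acts on a tree with an edge whose plane is $P$, and all members of $\mathcal T$ are elliptic in this tree.

The group $S$ is elliptic in $\mathsf T$, whereas the groups $T_m$ are not. So $P$ is parallel to no mirror. It follows that $H$ meets both sides of $P$ deeply. Otherwise the deep part of one side would lie in a single deep component of $H$, and $P$ would be parallel to the mirror bounding that component.

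Hence $H$ splits, relative to $\mathcal T$, over a surface group commensurable with $S$. This contradicts smallness and proves Claim 2.

**2.4 The manifold.** Build a $K(H,1)$ from graphs $K(A_v,1)$ and the products $F_e\times[0,1]$. Let $\partial$ be the closed surface corresponding to $\mathcal T$. By Claim 1, there is a map from $\partial$ to this space, inducing the given inclusions of groups, with two properties. It identifies a neighborhood of the curves with $\coprod\partial F_e\times[0,1]$, and it sends the rest of $\partial$ into the vertex spaces.

The rest of $\partial$, together with the surfaces $F_e\times\{0,1\}$, forms a closed surface $\Sigma$ mapping to the vertex spaces.

Orient the components of $\partial$ so that their coefficients in the boundary of $[H,\mathcal T]$ are positive. The Mayer–Vietoris image of $[H,\mathcal T]$ in $H_2(F_e,\partial F_e;\mathbb Q)$ has as boundary a positive combination of the oriented curves. So each $F_e$ has a compatible orientation, and $\Sigma$ is oriented.

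Any map from a closed connected oriented surface to a graph extends over a handlebody. Fill in the components of $\Sigma$ in this way, and add the products $F_e\times[0,1]$. We obtain a compact oriented 3-manifold $M$ with $\partial M=\partial$, and a map $f:M\to K(H,1)$.

Every component of $M$ has non-empty boundary. Lift one component to the cover corresponding to the image $H'$ of its fundamental group. We get a non-zero class in
$$H_3(H,\mathcal T;\mathbb Q[H/H'])\cong H^0(H;\mathbb Q[H/H']).$$
So $H'$ has finite index, and the class is a multiple of the transfer of $[H,\mathcal T]$. Its boundary therefore involves the entire preimage of $\partial$. Hence $M$ is connected and $H'=H$.

The map $f$ induces a morphism of graphs of groups that is bijective on edges and on edge groups, and onto on fundamental groups. Comparing the first Betti numbers of the graphs shows that there is just one handlebody $V_v$ over each vertex. Normal forms then show that each map $\pi_1V_v\to A_v$ is onto.

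Finally, $\chi(M)=\chi(\partial)/2=\chi(H)$ gives $\sum\chi(V_v)=\sum\chi(A_v)$. So these surjections are between free groups of equal rank, and they are isomorphisms. Thus $M$ is aspherical and realizes $(H,\mathcal T)$. Theorem 2.1 is proved. ∎

## 3. Main theorem

From now on, duality is over $\mathbb Z$ unless we say otherwise.

**3.1 Theorem.** *A $PD_3$ pair $(G,\mathcal S)$ with $\mathcal S\ne\emptyset$ is realizable if and only if $G$ is residually finite.*

Necessity is Hempel's theorem [He]. Sufficiency is proved in Section 4.

For the aspherical complex of a finite presentation, $H^2(G;\mathbb ZG)$ is the cokernel of the transposed matrix of Fox derivatives, taken over $\mathbb ZG$. By 1.1, the theorem therefore answers the question in the Introduction as follows.

**3.2 Corollary.** *Let $X$ be a finite connected aspherical 2-complex with group $G\ne1$. Then $X$ is homotopy equivalent to a compact orientable 3-manifold with non-empty incompressible boundary if and only if $G$ is residually finite and one-ended, and $H^2(G;\mathbb ZG)$ is the augmentation kernel of a permutation module.*

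**3.3 Corollary.** *A group $G$ is the group of a non-trivial knot in $S^3$ if and only if it is residually finite and has a subgroup $T\cong\mathbb Z^2$ such that $(G,\{T\})$ is a $PD_3$ pair and some element of $T$ normally generates $G$.*

*Proof.* Necessity is classical. Conversely, realize the pair by a manifold $M$. We may take the normal generator to be primitive in $T$. Dehn filling along it gives a simply connected closed manifold, which is $S^3$ by Perelman's theorem. ∎

Such a group therefore has Seifert surfaces and a genus $g$. By [FSW], the infimum of Turaev's norm of the generator of $H^1(G)$, over the finite 2-complexes without boundary having group $G$, is $2g-1$.

**3.4 Corollary.** *A residually finite $PD_3$ group that splits over a surface group, or contains $\mathbb Z^2$, is the fundamental group of a closed aspherical 3-manifold.*

*Proof.* In a splitting over a surface group, the vertex groups with their incident edge groups are $PD_3$ pairs [BE, Section 8]. Realize them by Theorem 3.1 and glue.

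If the group contains $\mathbb Z^2$, the algebraic torus theorem [DS] leaves three cases. The group is virtually polycyclic, or has an infinite cyclic normal subgroup, or splits over a virtually polycyclic subgroup. The first two cases are covered by [Th] and [Bo]. In the third, the edge group has infinite index and non-zero $H_2$ by (1.a), so it is $\mathbb Z^2$. ∎

**3.5 Remark.** Combined with the preprint [OA] and geometrization, Corollary 3.4 shows that a residually finite $PD_3$ group is a 3-manifold group if and only if it is hyperbolic or contains $\mathbb Z^2$. Nothing else in this paper uses [OA].

We do not prove that $PD_3$ pairs are residually finite. Nor do we settle the closed residually finite case in general.

## 4. Proof of Theorem 3.1

**4.1 Preliminaries on locally indicable quotients.** Let $X$ be a connected CW-complex with finitely generated fundamental group $\pi$. Assume that the chain complex of its universal cover is equivalent to a complex of finitely generated projective modules in degrees $0,\dots,3$. Assume also that a class $[X]\in H_3(X;\mathbb Z)$ gives Poincaré duality for all local systems.

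Let $N\trianglelefteq\pi$ have finite index. Let $K$ be the intersection of all normal subgroups of $N$ with locally indicable quotient. Then $K$ is normal in $\pi$. Set
$$\Gamma=\pi/K,\qquad\Gamma_0=N/K .$$
The group $\Gamma_0$ is locally indicable. Since local indicability passes to extensions, $H_1(K;\mathbb Q)=0$. Write $X_N$ and $X_K$ for the corresponding covers. Then $H^1(X_N;\mathbb Z)=H^1(\Gamma_0;\mathbb Z)$.

The finite subgroups of $\Gamma$ have bounded order. By [Li], $\Gamma$ acts cocompactly on a tree with finite edge groups and with finite or one-ended vertex groups $\Gamma_v$. Restricting to $\Gamma_0$ gives
$$\Gamma_0=V_1*\dots*V_s*F .$$
Here $F$ is free, and the $V_j$ represent the one-ended groups $V_v=\Gamma_v\cap\Gamma_0$.

The next lemma is a rational version of the decomposition theorems of Turaev [Tu1] and Crisp [Cr].

**4.2 Lemma.** *Each $V_j$ is the fundamental group of a closed orientable aspherical 3-manifold $M_j$.*

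*Proof.* Assume $s\ge1$, and set $\Lambda=\mathbb Q\Gamma_0$. By Mayer–Vietoris, $\Pi=H^1(\Gamma_0;\Lambda)$ is a finitely generated free module.

The complex $C_*(X_K;\mathbb Q)$ has $H_0=\mathbb Q$ and $H_1=H_3=0$. By duality,
$$H_2=H^1(N;\Lambda)=H^1(\Gamma_0;\Lambda)=\Pi .$$
Adding $\Pi$ in degree 3 turns this complex into a finite projective resolution of $\mathbb Q$ of length 3. So $\Gamma_0$ and its retracts $V_j$ are of type $FP$ over $\mathbb Q$, of dimension at most 3.

Duality also gives $H^2(X_N;\Lambda)=0$ and $H^3(X_N;\Lambda)=\mathbb Q$. Hence $H^2(\Gamma_0;\Lambda)=0$, and there is an exact sequence
$$0\to\Pi^*\to H^3(\Gamma_0;\Lambda)\to\mathbb Q\to0 .$$
This sequence splits over $V_j$, because $V_j$ is one-ended and $\Pi^*$ is free.

The cohomology $H^*(V_j;\mathbb QV_j)$ is concentrated in degree 3. Its top group $D_j$ is thus a non-zero $V_j$-submodule of $\mathbb Q\oplus\Pi^*$. But $\operatorname{Hom}_{V_j}(D_j,\mathbb QV_j)=H_3(V_j;\mathbb QV_j)=0$, so $D_j$ has no non-zero map to a free module. Hence $D_j$ is the trivial module $\mathbb Q$.

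So $V_j$ is a locally indicable $PD_3$ group over $\mathbb Q$, and Theorem 2.1 applies. ∎

The image of $[X_N]$ in $H_3(\Gamma_0;\mathbb Z)$ is $\sum_j d_j[M_j]$ with $d_j\in\mathbb Z$. Call a vertex $v$ *good* if $V_v$ is conjugate in $\Gamma_0$ to some $V_j$ with $d_j=\pm1$.

**4.3 Lemma.** *If $v$ is good, then $\Gamma_v$ is a torsion-free, homologically coherent $PD_3$ group over $\mathbb Q$.*

*Proof.* Cap product with $[X]$ gives maps $\kappa:H^3(\Gamma;A)\to H_0(\Gamma;A)$, natural in the module $A$.

Since the edge groups are finite, $H^3(\Gamma;\mathbb Z\Gamma)$ is the direct sum of the groups $H^3(\Gamma_w;\mathbb Z\Gamma)$, over orbit representatives $w$. Let $\varepsilon$ be the class whose component at $v$ is a generator of $H^3(\Gamma_v;\mathbb Z\Gamma_v)\cong\mathbb Z$, and whose other components vanish. By Shapiro's lemma, $\kappa(\varepsilon)=\pm d_j=\pm1$. As $\kappa$ commutes with right multiplication, $\Gamma_v$ acts trivially on $H^3(\Gamma_v;\mathbb Z\Gamma_v)$.

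Suppose that $C=\langle g\rangle\le\Gamma_v$ has prime order $p$. Use the superscript $C$ for invariants under right multiplication. Multiplying alternately by $g-1$ and by $1+g+\dots+g^{p-1}$ gives an exact sequence
$$0\to(\mathbb Z\Gamma_v)^C\to\mathbb Z\Gamma_v\to\mathbb Z\Gamma_v\to\cdots .$$
The cohomology $H^*(\Gamma_v;\mathbb Z\Gamma_v)$ is concentrated in degree 3, where $g-1$ acts as zero. So the generator lifts to $H^3(\Gamma_v;(\mathbb Z\Gamma_v)^C)$.

Set $A=(\mathbb Z\Gamma)^C\cong\mathbb Z[\Gamma/C]$. For each edge group, $H^3(\Gamma_e;A)$ is a sum of third integral cohomology groups of finite cyclic groups, so it vanishes. By Mayer–Vietoris, $\varepsilon$ comes from $H^3(\Gamma;A)$.

The inclusion $A\subset\mathbb Z\Gamma$ induces multiplication by $p$ on $H_0=\mathbb Z$. Thus $p$ divides $\kappa(\varepsilon)$, a contradiction. So $\Gamma_v$ is torsion-free.

The remaining properties are inherited from the finite-index subgroup $V_v$, by Lemmas 4.2 and 1.3. ∎

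**4.4 Lemma.** *Let $G$ be finitely generated, torsion-free and one-ended. Let $G_1\supset G_2\supset\cdots$ be characteristic subgroups with trivial intersection. For each $n$, let $\Gamma_n$ act on a tree with trivial edge groups, and let $h_n:G\to\Gamma_n$ have kernel contained in $G_n$. Then $h_n(G)$ fixes a vertex for all large $n$.*

*Proof.* Suppose not, and pass to a subsequence for which no $h_n(G)$ fixes a vertex. Let $\|h_n\|$ be the minimum, over base points, of the maximal displacement of a fixed finite generating set of $G$.

Precompose each $h_n$ with an automorphism of $G$ so as to minimize $\|h_n\|$. The kernel remains in $G_n$. So each $g\neq1$ has $h_n(g)\ne1$ for all large $n$.

If $\|h_n\|$ has a bounded subsequence, then $G$ acts on an ultralimit of the trees, with trivial edge groups and no fixed vertex. This is impossible for a one-ended group.

So $\|h_n\|\to\infty$. The actions are uniformly acylindrical, and we apply the Rips–Sela shortening argument in the form [GH, Theorem 5.29]. It states that, for a divergent sequence with trivial stable kernel whose source does not split over a finite group, some $h_n$ can be shortened by an automorphism of the source. This contradicts minimality. ∎

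**4.5 Closing up the pair.** Let $(G,\mathcal S)$ be a $PD_3$ pair with $\mathcal S\neq\emptyset$. Take a $K(G,1)$ complex $X_0$ containing the closed oriented surface $\partial$ that represents $\mathcal S$.

This surface is null-homologous in $X_0$, hence null-bordant. So it bounds a compact connected oriented 3-manifold $W_0$ with a map $W_0\to X_0$ extending the inclusion. Set
$$W_1=W_0\,\#\,(S^1\times S^2).$$
Let $\tau$ be the new free generator of $\pi_1W_1$. Extend the map over $W_1$, sending $\tau$ to 1.

By the Lagrangian property, some loop $\gamma$ in $\partial$ is non-zero in $H_1(G;\mathbb Q)$. Choose disjoint knots $k_1,k_2$ in the interior of $W_1$ representing $\tau$ and $\gamma\tau$.

Replace a tubular neighborhood $D^2\times S^1$ of each knot by a *block* $\Sigma\times S^1$, where $\Sigma$ is a torus with one hole. This is a standard way of creating triple cup products; compare [Su]. Call the result $W$. Pinching $\Sigma$ to $D^2$ gives a map $W\to W_1$.

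Set $X=X_0\cup_\partial W$ and $\pi=\pi_1X$. By Mayer–Vietoris, $X$ satisfies the hypotheses of 4.1. There is a retraction $X\to X_0$. Thus $G\le\pi$, and we have a retraction $\rho:\pi\to G$.

**4.6 Proof of Theorem 3.1.** Suppose that $G$ is residually finite. Let $G_n$ be the intersection of its subgroups of index at most $n$. Fix $n$, and apply 4.1 to $N=\rho^{-1}(G_n)$. The map $h:G\to\Gamma$ has kernel contained in $G_n$.

We identify $H_1(X_N;\mathbb Q)$ with
$$H_1(\Gamma_0;\mathbb Q)=\bigoplus_jH_1(V_j;\mathbb Q)\oplus H_1(F;\mathbb Q).$$
Call a summand $H_1(V_j;\mathbb Q)$ *good* if $d_j=\pm1$.

Since $\rho$ kills $\pi_1\Sigma$, each component of the preimage of a block in $X_N$ is again a copy of $\Sigma\times S^1$.

**Claim 1.** *The class $t$ of the circle factor of any lifted block lies in a good summand.*

First, some integral class $z\in H^1(X_N;\mathbb Z)$ has $z(t)=1$. Indeed, the sphere of the summand $S^1\times S^2$ lifts to the cover of $X_0\cup W_1$, with one lift for each element of $G/G_n$. A lift of $k_1$ has intersection number $\pm1$ with one of these spheres. If $q$ is the order of $\gamma$ in $G/G_n$, then a lift of $k_2$ has intersection number $\pm1$ with $q$ distinct spheres. Pull back the dual class of one such sphere under the pinch.

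Let $\alpha,\beta\subset\Sigma$ be simple closed curves meeting once. Let $b,c\in H^1(X_N;\mathbb Z)$ be dual to the tori $\alpha\times S^1$ and $\beta\times S^1$ in the lifted block. The classes $b,c,z$ show that $\alpha,\beta,t$ are linearly independent.

Write $\mu(x,y,w)=\langle x\cup y\cup w,[X_N]\rangle$, and regard $\mu(x,y,\cdot)$ as a rational homology class. Evaluating on the two tori gives, for every $x$,
$$\mu(b,x,\cdot)\in\langle\alpha,t\rangle,\qquad \mu(x,c,\cdot)\in\langle\beta,t\rangle,\qquad\mu(b,c,\cdot)=\pm t .$$

On the other hand, $\mu$ is the direct sum of the cup product forms of the $M_j$, multiplied by the $d_j$, and the zero form on $H^1(F)$. Let $b_j,c_j$ be the components of $b,c$ in $H^1(V_j;\mathbb Z)$. Then
$$t_j:=\mu(b_j,c_j,\cdot)=\mu(b,c_j,\cdot)=\mu(b_j,c,\cdot)$$
lies in $\langle\alpha,t\rangle\cap\langle\beta,t\rangle=\mathbb Qt$.

The classes $t_j$ lie in the independent summands $H_1(V_j;\mathbb Q)$, and their sum is $\pm t$. So $t_j=\pm t$ for exactly one $j$. Evaluating on $z$ shows that $d_j$ divides 1. This proves Claim 1.

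**Claim 2.** *The class of $\gamma^q$ in $H_1(X_N;\mathbb Q)$ is non-zero and lies in the sum of the good summands.*

It is non-zero because $\rho$ sends it to $q[\gamma]$.

In the cover of $X_0\cup W_1$, a lift of $k_2$ is homologous to $\gamma^q$ plus $q$ lifts of $k_1$. Inserting the blocks only adds to $H_1$ a direct summand spanned by the curves $\alpha,\beta$. So the same relation holds in $X_N$, with the circle factors of the blocks in place of the lifted knots. Now Claim 2 follows from Claim 1.

We can now finish the proof. By Lemma 4.3, all edges at a good vertex have trivial stabilizer. Collapse the edges of the $\Gamma$-tree that have non-trivial stabilizer. The new tree has trivial edge groups, and the good vertices keep their stabilizers.

By Lemma 4.4, for large $n$ the group $h(G)$ fixes a vertex $w$ of the new tree. In the decomposition of $H_1(\Gamma_0;\mathbb Q)$ given by this tree, the class of $\gamma^q$ lies in the summand belonging to $w$. By Claim 2, $w$ is good.

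The homomorphism $\pi\to H_1(G;\mathbb Z)/\mathrm{Tors}$ kills $K$ and is non-zero on $\gamma$. Hence $b_1(\Gamma_w)>0$. By Lemma 4.3 and the observation following Lemma 1.4, the group $\Gamma_w$ is locally indicable.

So, for every large $n$, the group $G$ has a locally indicable quotient with kernel contained in $G_n$. Since $\bigcap_n G_n=1$, the group $G$ is locally indicable. By Theorem 2.1, the pair $(G,\mathcal S)$ is realizable. ∎
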